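\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\wV}{\widetilde V}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Diff}{Diff}
\numberwithin{equation}{section}

\title{On the irregularity of multiple planes and of $n$-gonal fibrations}
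\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a generic cover of degree $n$ of the plane, or of a rational ruled surface, has irregularity at most $Cn^{13}$, whatever the degree of the branch curve. For the corresponding $n$-gonal pencils this replaces Xiao's bound $(g+1)/2$ by one which does not involve the genus. Over any base, and under a nondegeneracy assumption, the slope is at least $12-Cn^6/q_f$. The reason is that the branch curve of a very irregular cover solves a differential equation of low degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with fibrations $f\colon S\to B$ of a smooth complex projective surface over a smooth curve, whose general fiber $F$ has genus $g\ge2$ and carries a pencil of degree $n$. We study the \emph{relative irregularity} and, when $f$ is not locally trivial, the \emph{slope}:
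$$
q_f:=q(S)-g(B),\qquad s(f):=\frac{K_f^2}{\chi_f},
$$
where $K_f=K_S-f^\star K_B$ and $\chi_f=\deg f_\star\sO_S(K_f)$.

When the pencils on the fibers fit together, $S$ is a cover of a ruled surface. Beorchia and Zucconi \cite{BeZ} use such covers to bound the slope for $n=4$. The effect of $q_f$ on the slope has been studied by Xiao \cite{X1} and by Barja and Zucconi \cite{BaZ}, among others, and Lu and Zuo \cite{LZ} proved that $s(f)\ge 4(g-1)/(g-q_f)$ when $q_f\le g/2$. As for $q_f$ itself, Xiao \cite{X2} showed that $q_f\le (g+1)/2$ if $B=\mP^1$. He conjectured the same for every base, but Pirola \cite{P} found an example with $g=4$ and $q_f=3$. For non-isotrivial fibrations, Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN} obtained $q_f\le g-\mathrm{Cliff}(F)$, which says little when the gonality is small.

The parallel question for covers of $\mP^2$ is much older. De Franchis \cite{dF} related irregular double planes to pencils of curves, and Zariski \cite{Z} computed the irregularity of cyclic planes branched along cuspidal curves. For the latter, Cogolludo-Agust\'in and Libgober \cite{CL} gave a bound which is linear in the degree of the branch curve. By Lazarsfeld's theorem \cite{La} a smooth cover of $\mP^m$ of degree $n\le m$ is regular, but for surfaces this concerns only double planes. We know of no earlier bound for generic multiple planes of a given degree $n\geq 3$ which is independent of the branch curve.

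\subsection{Our result}

A finite morphism $\pi\colon S\to Y$ of degree $n\ge 2$ between smooth connected projective surfaces is a \emph{generic cover} if its branch curve $D$ is irreducible, has only ordinary nodes and cusps, and, apart from unramified sheets, $\pi$ consists of:
\begin{itemize}
\item one fold $(t,z)\mapsto(t,z^2)$ over a smooth point of $D$;
\item two folds, one for each branch, over a node;
\item one sheet $(t,z)\mapsto(t,z^3+tz)$ over a cusp.
\end{itemize}
These are the covers which appear in Chisini's conjecture; see \cite{Ku}. For fixed $n$ and $Y$ they do not form a bounded family.

By a ruled surface we mean a $\mP^1$-bundle over a curve. The \emph{class} of a reduced plane curve is the sum of the degrees of the duals of its components, with lines counting as zero.

\begin{main}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item Let $Y$ be $\mP^2$ or a rational ruled surface, and let $\pi\colon S\to Y$ be a generic cover of degree $n$. Then
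$$q(S)\le Cn^{13}.$$
In particular, a fibration over $\mP^1$ obtained by composing $\pi$ with a ruling satisfies $q_f\le Cn^{13}$, in every genus.

\item Let $S$ be smooth and projective, and let $\pi\colon S\to\mP^2$ be any generically finite morphism of degree $n\geq2$ with doubly transitive monodromy. If its branch curve has degree $b$ and class $b^*$, then
$$q(S)\,(b+b^*)\le Cn^{11}b^2 .$$

\item Let $f\colon S\to B$ be a semistable fibration, not locally trivial, over a curve of any genus. Assume that $f$ factorises through a generic cover of degree $n$ of a ruled surface over $B$. Assume also that a general divisor of the $g^1_n$ imposes $n-1$ conditions on the image of $H^0(S,\Omega^1_S)$ in $H^0(F,K_F)$. Then
$$s(f)\ge 12-\frac{Cn^6}{q_f}.$$
\end{enumerate}
\end{main}

\begin{rem}
The incidence surface of a general plane curve of degree $n\geq 2$ is a generic cover of the dual plane, with $q=\binom{n-1}{2}$. So the best exponent in (1) lies between $2$ and $13$. The dependence on $b$ and $b^*$ in (2) is optimal: a double plane branched along $2q+2$ members of a general pencil of degree $m$ has irregularity $q$, with $b=(2q+2)m$ and $b+b^*=(2q+2)m^2$.

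The theorem does not settle Xiao's problem for arbitrary fibrations. We do not know whether the last assumption in (3) can be dropped. The method does not apply to cyclic planes of degree at least three.
\end{rem}

All three statements come from Section 3, where we construct a web of small degree which is tangent to the branch curve. When $n=2$ this web is the pencil of de Franchis.

We start from the classical fact that holomorphic $2$-forms on $S$ have trace zero on $Y$, which was used to bound degrees of maps by Alzati and Pirola \cite{AP}. We read it as a differential system for the abelian integrals of $S$. The flag that we attach to this system is a variant of the osculating flag of Griffiths and Harris \cite{GH}, and its degrees are handled as in the Pl\"ucker formulas. The use of the Hodge Index Theorem and of the Bogomolov--Miyaoka--Yau inequality for generic covers follows the work of Kulikov \cite{Ku} and Nemirovski \cite{N}.

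\subsection{The contents of each section}

Section 2 collects what we need on forms of trace zero, on slopes of vector bundles, and on the invariants of generic covers.

In Section 3 we define a long flag of subsheaves of the trivial bundle of holomorphic forms. The determinants of its second fundamental forms are tangent to the branch curve (Proposition \ref{tangency}), and one of them has small degree (Theorem \ref{web}).

In Section 4 we deduce the Main Theorem.

\section{Preliminary results}

In this section and in the next, $Y$ is a smooth projective surface with $p_g(Y)=0$, and $\pi\colon S\to Y$ is a generically finite morphism of degree $n\ge2$ from a smooth projective surface, with doubly transitive monodromy. We denote by $D$ the reduced branch divisor of the finite part of its Stein factorisation. We put $r:=n-1$.

\subsection{Forms of trace zero}

Let $\mK=\mC(Y)$ and $\Omega=\Omega^1_{\mK/\mC}$. We fix a transcendence basis of $\mK$, with associated derivations $\partial_1,\partial_2$. Finite-dimensional $\mK$-vector spaces will also be regarded as vector bundles on small Zariski open subsets of $Y$.

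Let $L\subset\mC(S)$ be the space of functions of trace zero. It has dimension $r$ over $\mK$. It carries the connection $d$ and the nondegenerate form $\langle a,a'\rangle=\Tr(aa')$, which is compatible with $d$. The horizontal local sections of $L$ are the functions of trace zero which are constant on each sheet. We call them \emph{constants}.

Let $V$ be the space of holomorphic $1$-forms on $S$ of trace zero, and set
$$q:=\dim V=q(S)-q(Y).$$
Let $M\subset L\otimes\Omega$ be the $\mK$-span of $V$. Finally, let $\sL\subset\pi_\star\sO_S$ be the locally free sheaf of functions of trace zero, and put $\sA:=\sL\otimes\Omega^1_Y(D)$.

\begin{lem}\label{basic}
\begin{enumerate}
\item The only $\mK$-subspaces of $L$ which are stable under $d$ are $0$ and $L$.
\item We have $\langle\alpha\wedge\alpha'\rangle=0$ for all $\alpha,\alpha'\in M$.
\item We have $d\sL\subset\sA$ and $V\subset H^0(Y,\sA)$, and the trace form embeds $\sL^\vee$ in $\sL(D)$.
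\end{enumerate}
\end{lem}

\begin{proof}
A stable subspace defines a subrepresentation of the sum-zero part of the permutation representation of the monodromy group. This part is irreducible by double transitivity, whence (1).

For $\omega,\omega'\in V$ the trace of $\omega\wedge\omega'$ is a holomorphic $2$-form on $Y$, so it vanishes. This gives (2).

It is enough to check (3) in codimension one. There $\pi$ is a union of sheets $y=z^e$, and the claims follow from $dz=z\,dy/(ey)$ and from the fact that the inverse different is generated by $z/y$.
\end{proof}

On the space $\wV:=L\oplus(\mK\otimes V)$ we define a connection by
$$
\nabla\Big(a,\sum a_i\otimes\omega_i\Big)=\Big(da-\sum a_i\omega_i,\ \sum da_i\otimes\omega_i\Big).
$$
Its horizontal local sections are the pairs $(u,du)$, where $u$ is a holomorphic local section of $L$ with $du\in V$. We call such a $u$ a \emph{primitive}. The fiber of $\wV$ at a general point is thus the space of germs of primitives, and $L\subset\wV$ is the subbundle of constants.

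\begin{lem}\label{stable}
Every nonzero $\nabla$-stable subspace of $\wV$ contains $L$.
\end{lem}

\begin{proof}
Otherwise it meets $L$ in $0$, by Lemma \ref{basic} (1), and projects isomorphically onto a stable subspace of $\mK\otimes V$. The reduced echelon basis of the latter is horizontal, so it contains some $0\ne\omega\in V$. The lift $(a,\omega)$ of $\omega$ is then horizontal, that is $\omega=da$. A rational function with holomorphic differential is constant, so we have a contradiction.
\end{proof}

\subsection{Slopes along a test curve}

A \emph{test curve} is a general member $\Gamma$ of a family of smooth irreducible curves which covers $Y$ and has no base points. We shall use finitely many torsion free sheaves on $Y$, and maps between them, all defined independently of $\Gamma$. So we may assume that the sheaves are locally free along $\Gamma$, and that the maps keep their generic rank on $\Gamma$.

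For a vector bundle $E$ on $\Gamma$, let $\mu_{\max}(E)$ be the largest Harder--Narasimhan slope, and let $\|E\|$ be the largest absolute value of such a slope. We use the same symbols for sheaves on $Y$, after restriction to $\Gamma$. Recall that $\mu_{\max}$ is additive for tensor products, and that the norm of an extension is at most the larger of the two norms.

\begin{lem}\label{norms}
\begin{enumerate}
\item The slopes of $\sL$ on $\Gamma$ lie in the interval $[-D\cdot\Gamma,0]$.
\item Let $\varphi\colon E\to E'$ be a map of vector bundles on $\Gamma$ with $\|E\|,\|E'\|\le a$. Then $\|\ker\varphi\|\le2a\rk E$, and the cokernel modulo torsion has norm at most $2a\rk E'$.
\end{enumerate}
\end{lem}

\begin{proof}
On the Galois closure, $\sL$ maps to a trivial bundle, injectively outside $D$. Hence $\mu_{\max}(\sL)\le0$. The lower bound in (1) follows from $\sL^\vee\subset\sL(D)$.

A subbundle $E_1\subset\ker\varphi$ has slope at most $a$. The quotient $\ker\varphi/E_1$ has degree
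$$\deg E-\deg(\operatorname{im}\varphi)-\deg E_1\ge-2a\rk E.$$
This proves the claim on the kernel, and the other one is dual to it.
\end{proof}

\subsection{The invariants of a generic cover}

Let $D_0\subset Y$ be an irreducible curve. Its \emph{normal bundle} $N$ is the line bundle on the normalisation obtained as the quotient of $T_Y$ by the tangent lines of the branches of $D_0$. There is a nonzero map $\sO(-D_0)\to N^\vee$, so
\begin{equation}\label{NleD}
\deg N\le D_0^2 .
\end{equation}

\begin{lem}\label{generic}
Let $\pi$ be a generic cover with monodromy group $\mathfrak S_n$. Let $R$ be its ramification curve and $N$ the normal bundle of $D$. Then:
\begin{enumerate}
\item $c_2(S)=n\,c_2(Y)+K_Y\cdot D+\deg N$;
\item $D^2\le n(n-1)R^2-(n-1)(n-2)\deg N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ have $\nu$ nodes and $c$ cusps. The curve $R$ is the normalisation of $D$; let $\gamma$ be its genus. Since $K_S=\pi^\star K_Y+R$, adjunction on $S$ and on $Y$ gives
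$$2\gamma-2=2R^2+K_Y\cdot D=D^2+K_Y\cdot D-2\nu-2c .$$
The differential of $R\to Y$ has a simple zero at each cusp and no other zeros. Therefore
\begin{equation}\label{plucker}
D^2=2R^2+2\nu+2c,\qquad \deg N=2\gamma-2-c-K_Y\cdot D=2R^2-c .
\end{equation}
Counting the points in the fibers of $\pi$ we find $c_2(S)=n\,c_2(Y)+2\gamma-2-c$, which is (1).

By (\ref{plucker}), statement (2) is equivalent to
\begin{equation}\label{nodes}
2\nu\le n(n-3)c-(n-2)(n-3)R^2 .
\end{equation}
Both sides vanish if $n\le3$. Let $n\ge4$. The local forms of $\pi$ show that its Galois closure $\widetilde S$ is smooth. Let $R_{ij}\subset\widetilde S$ be the curve fixed by the transposition $(ij)$. Over a node there are $n!/4$ points, at each of which two curves $R_{ij},R_{kl}$ with disjoint indices cross. Over a cusp there are $n!/6$ points, at each of which three curves $R_{ij},R_{ik},R_{jk}$ meet pairwise transversally. Moreover $R$ pulls back to $\sum_{j>1}R_{1j}$. By symmetry,
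\begin{gather*}
R_{12}\cdot R_{34}=2\nu\,(n-4)!,\qquad R_{12}\cdot R_{13}=c\,(n-3)!,\\
R_{12}^2=(R^2-c)\,(n-2)!\,.
\end{gather*}
The divisor $R_{12}+R_{34}-R_{13}-R_{24}$ is orthogonal to the pull back of an ample class of $Y$. By the Hodge Index Theorem its square is not positive, that is
$$R_{12}^2+R_{12}\cdot R_{34}-2R_{12}\cdot R_{13}\le0 .$$
This is (\ref{nodes}).
\end{proof}

\section{Holomorphic forms and webs tangent to the branch curve}

\subsection{A differential system for the primitives}

Every primitive is killed by the first order operator
$$\Phi\colon L\to (L\otimes\Omega)/M,\qquad \Phi(u)=du \bmod M .$$
The system $\Phi u=0$ may have solutions which depend on arbitrary functions of two variables. We first parametrise these solutions, and then we work modulo them.

Let $\sD=\mK\langle\partial_1,\partial_2\rangle$. This is a Noetherian domain, so it has a skew field of fractions (see \cite[Chapter 2]{MR}), and ranks of matrices are taken over this skew field. The operators of order at most $k$ form a space of dimension $\eta_k:=\binom{k+2}{2}$ over $\mK$, both on the left and on the right.

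After choosing bases, $\Phi$ is a matrix over $\sD$ with $r$ columns. Let $p$ be its rank, let $m=r-p$, and let $\Phi'$ consist of $p$ left independent rows of $\Phi$. Let $P_1,\dots,P_h$ be a right $\mK$-basis of the space of operators $Q\colon\mK\to L$ of order at most $2r$ with $\Phi Q=0$. We set
$$P=(P_1,\dots,P_h)\colon\mK^h\to L,$$
where $h=0$ is allowed.

\begin{lem}\label{rankP}
The matrix $P$ has rank $m$.
\end{lem}

\begin{proof}
The rank $m'$ of $P$ is at most $m$. The equation $\Phi Q=0$ is equivalent to $\Phi'Q=0$, and it is right $\mK$-linear. Hence
$$h\ge r\eta_{2r}-p\,\eta_{2r+1}=m\eta_{2r}-p(2r+2)>(m-1)\eta_{2r},$$
because $\eta_{2r}=(2r+2)(2r+1)/2$ and $p\le r$. On the other hand, a suitable projection onto $m'$ coordinates is injective on the right span of the columns of $P$. So $h\le m'\eta_{2r}$, and $m'=m$.
\end{proof}

Let $J^kL$ be the bundle of $k$-jets of $L$, and let $I_k\subset J^kL$ be the subspace of $k$-jets of sections of the form $P\phi$. Its annihilator consists of the operators $\tau\colon L\to\mK$ of order at most $k$ such that $\tau P=0$. Taking the $k$-jet of a primitive is a $\mK$-linear map $\wV\to J^kL$. We denote by $\wV_k$ the preimage of $I_k$. Clearly $\wV_{k+1}\subset\wV_k$.

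\begin{prop}\label{filtration}
\begin{enumerate}
\item The codimension of $\wV_k$ in $\wV$ is at most $r(k+1)$.
\item $\nabla\wV_{k+1}\subset\wV_k\otimes\Omega$.
\item $\wV_{5r}\cap L=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The derivatives of order at most $k-1$ of the rows of $\Phi'$ are $p\,\eta_{k-1}$ independent linear forms on $J^kL$. They vanish on $I_k$ and on the image of $\wV$. By Lemma \ref{rankP} the matrix $P$ has $m$ left independent rows. Their derivatives of order at most $k$ are independent, so $\dim I_k\ge m\eta_k$. The codimension is therefore at most
$$r\eta_k-p\,\eta_{k-1}-m\eta_k=p(k+1).$$

(2) Write a section of $\wV_{k+1}$ locally as $\sum a_i\otimes u_i$, where the $u_i$ are primitives and the $a_i$ are functions. Let $\tau$ annihilate $I_k$ and let $\partial$ be a derivation. Then $\tau$ and $\partial\tau$ annihilate $I_{k+1}$, so
$$\sum a_i\,\tau(u_i)=0,\qquad \sum a_i\,\partial\tau(u_i)=0 .$$
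Differentiating the first equation, we get $\sum(\partial a_i)\,\tau(u_i)=0$.

(3) Consider the bidifferential operator
$$\alpha(\phi,\phi')=\langle P\phi,\,dP\phi'\rangle,$$
which has values in $1$-forms and total order at most $4r+1$. Since $dP\phi$ and $dP\phi'$ are sections of $M$, Lemma \ref{basic} (2) gives $d\alpha=0$.

We claim that $\alpha=d\beta$ for a bidifferential operator $\beta$ of total order at most $4r$. The leading symbol of $\alpha$ is a pair $(a_1,a_2)$ of matrices of homogeneous polynomials in two covectors $\xi,\xi'$. From $d\alpha=0$ we get $(\xi_1+\xi_1')a_2=(\xi_2+\xi_2')a_1$, so $a_i=(\xi_i+\xi_i')a$ for some $a$. Subtracting the differential of an operator with symbol $a$ lowers the order of $\alpha$. The claim follows by induction.

Let $x$ be a general point, with maximal ideal $\mathfrak m$. We shall use the following fact.

\smallskip
$(\ast)$ \emph{Let $T=\sum t_I\partial^I$ be a germ of differential operator at $x$, of order at most $4r$. If the coefficients of $d\circ T$ lie in $\mathfrak m^{4r+1}$, then those of $T$ lie in $\mathfrak m$.}
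\smallskip

\noindent
Indeed, for $I'=I+(1,0)$ the coefficient of $\partial^{I'}$ in $\partial_1T$ is $t_I+\partial_1t_{I'}$. Descending induction on $|I|$ gives $t_I\in\mathfrak m^{|I|+1}$.

Now let $v,v'$ be constants whose $(4r+1)$-jets at $x$ agree with those of $P\phi$ and $P\phi'$ respectively. We apply $(\ast)$ to the operators
$$\beta(\,\cdot\,,\phi')\qquad\text{and}\qquad \beta(\phi,\,\cdot\,)-\langle v,P(\,\cdot\,)\rangle,$$
whose differentials are $\langle P(\,\cdot\,),dP\phi'\rangle$ and $\langle P\phi-v,dP(\,\cdot\,)\rangle$. The first gives $\beta(\phi,\phi')(x)=0$. The second gives $\beta(\phi,\phi')(x)=\langle v,v'\rangle$. Hence $\wV_{4r+1}\cap L$ is isotropic, and its dimension is at most $\lfloor r/2\rfloor$.

If $\wV_k\cap L=\wV_{k+1}\cap L$ for some $k\ge4r+1$, this space is stable by (2), and so it is zero by Lemma \ref{basic} (1). Thus the dimension drops at each step until it vanishes. Since $4r+1+\lfloor r/2\rfloor\le5r$, we are done.
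\end{proof}

\subsection{The derived flag}

Let $W_0\subset\mK\otimes V$ be the projection of $\wV_{5r+1}$. By Proposition \ref{filtration} (3) this projection has an inverse $\lambda\colon W_0\to\wV_{5r+1}$. We put $W_{-1}=\mK\otimes V$ and, for $i\ge0$,
$$
W_{i+1}:=\{v\in W_i\mid dv\in W_i\otimes\Omega\},\qquad G_i:=W_{i-1}/W_i,\qquad \rho_i:=\dim G_i .
$$
By Proposition \ref{filtration} (2), $W_i$ contains the projection of $\wV_{5r+1+i}$. Hence
\begin{equation}\label{codim}
\rho_0+\dots+\rho_i=\codim W_i\le r(5r+2+i).
\end{equation}
For $v\in W_1$, both $\nabla\lambda(v)$ and $\lambda(dv)$ lie in $\wV_{5r}\otimes\Omega$ and project to $dv$. Therefore
\begin{equation}\label{lift}
\nabla\lambda(v)=\lambda(dv)\qquad(v\in W_1).
\end{equation}

Differentiation induces injective $\mK$-linear maps
$$\theta_i\colon G_{i+1}\to G_i\otimes\Omega .$$
Since $\partial_1$ and $\partial_2$ commute, their compositions embed $G_i$ in $G_0\otimes\Sym^i\Omega$. Under these embeddings $\theta_i(\partial)\colon G_{i+1}\to G_i$ is the contraction with $\partial$.

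\begin{lem}\label{ranks}
\begin{enumerate}
\item There is a derivation $\partial$ such that $\theta_i(\partial)$ is injective for all $i\ge5r$. Moreover $5r\ge\rho_{5r}\ge\rho_{5r+1}\ge\cdots$.
\item If $i\ge1$ and $r(5r+1+i)<q$, then $\rho_i\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
There is an index $1\le j\le5r$ with $\rho_j\le j$. Otherwise we would have $\codim W_{5r}\ge5r(5r+3)/2>r(10r+2)$, against (\ref{codim}).

Nonzero tensors $w\otimes\xi^j$, with $j+1$ pairwise non-proportional covectors $\xi$, are linearly independent. So we can choose $\xi\neq0$ such that $G_j$ contains no nonzero tensor $w\otimes\xi^j$. By contraction, no $G_i$ with $i\ge j$ contains a nonzero tensor $w\otimes\xi^i$. If $\partial\neq0$ is killed by $\xi$, this means that $\theta_i(\partial)$ is injective for $i\ge j$. This proves (1).

In (2) we have $W_{i-1}\ne0$ by (\ref{codim}). If $W_i=W_{i-1}$, then $\lambda(W_i)$ is stable by (\ref{lift}), and it meets $L$ in $0$. This contradicts Lemma \ref{stable}.
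\end{proof}

We now extend the flag over the whole of $Y$. Set
$$\sW_i:=W_i\cap(\sO_Y\otimes V),\qquad \sG_i:=\sW_{i-1}/\sW_i .$$
The sheaves $\sG_i$ are torsion free. The connection on $\sO_Y\otimes V$ is trivial, so $\theta_i$ is a regular map $\sG_{i+1}\to\sG_i\otimes\Omega^1_Y$, with no poles along $D$. Whenever $\rho_i=\rho_{i+1}=\rho\ge1$ we obtain a section
$$
\Theta_i:=\det\theta_i\in H^0\big(Y,\Sym^\rho\Omega^1_Y\otimes H_i\big),\qquad H_i:=\det\sG_i\otimes(\det\sG_{i+1})^{-1}.
$$
By Lemma \ref{ranks} it is nonzero if $i\ge5r$.

\subsection{Tangency along the branch curve}

\begin{prop}\label{tangency}
Let $i\ge1$ and $\rho_i=\rho_{i+1}\ge1$. Then $\Theta_i$ vanishes on the tangent vectors of $D$ at its smooth points.
\end{prop}

\begin{proof}
Let $D_0$ be a component of $D$. Choose $t,y\in\mK$ which are local coordinates at a general point of $D_0$, with $D_0=\{y=0\}$. Over a small bidisc, $S$ has a sheet $\Delta$ with coordinates $(t,z)$, where $y=z^e$ and $e\ge2$. Let $\zeta$ generate the deck group of $\Delta$.

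Choose holomorphic functions $F_\omega$ on $\Delta$ with $dF_\omega=\omega$, depending linearly on $\omega\in V$. We define a $\mK$-linear map from $\wV$ to the meromorphic functions on $\Delta$:
$$
\chi\Big(a,\sum a_j\otimes\omega_j\Big):=(1-\zeta^\star)\Big(a-\sum a_jF_{\omega_j}\Big).
$$
It satisfies $\chi(\nabla_\partial w)=\partial\chi(w)$ for every derivation $\partial$, so its kernel is stable. The kernel does not contain $L$, because the functions in $\mC(S)=\mK\oplus L$ separate the points of a general fiber of $\pi$. By Lemma \ref{stable}, $\chi$ is injective.

Thus $\psi:=\chi\circ\lambda$ is injective on $W_0$, and by (\ref{lift})
\begin{equation}\label{psi}
\psi(\partial v)=\partial\psi(v)\qquad(v\in W_1).
\end{equation}
Because of the factor $1-\zeta^\star$, the Laurent expansion of $\psi(v)$ in $z$ has no constant term.

We localise at the generic point of $D_0$, and we call $\sO$ the local ring. The $\sO$-modules $\sW_{i-1}$ and $\sW_i$ are nonzero and finitely generated. For $j=i-1,i$, let $o_j$ be the least order in $z$ of $\psi(v)$, as $v$ ranges over $\sW_j$.

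Let $v\in\sW_i$ attain $o_i$. Since $o_i\ne0$, the function $\partial_y\psi(v)$ has order exactly $o_i-e$. As $\partial_yv\in\sW_{i-1}$, equation (\ref{psi}) gives $o_{i-1}<o_i$.

On the other hand, $\partial_t$ does not lower the order in $z$. So, again by (\ref{psi}), $\psi$ has order at least $o_i$ on the submodule of $\sW_{i-1}$ generated by $\sW_i$ and $\partial_t\sW_i$. This submodule is therefore proper. In other words $\theta_i(\partial_t)\colon\sG_{i+1}\to\sG_i$ is not surjective over $\sO$, and its determinant $\Theta_i(\partial_t)$ vanishes along $D_0$.
\end{proof}

\subsection{The degree of the web}

\begin{prop}\label{small}
Assume $q\ge100r^2$. Let $\Gamma$ be a test curve, and let $\mu\ge0$ satisfy $\mu_{\max}(\sG_j)\le\mu$ for all $j$. Then there is an index $i\ge5r$ such that $1\le\rho_i=\rho_{i+1}\le5r$ and
$$H_i\cdot\Gamma\le\frac{400\,r^4\mu}{q}.$$
\end{prop}

\begin{proof}
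There are at least $q/(2r)-5r\ge 0.45\,q/r$ integers $i$ with $5r\le i\le q/(2r)$. By Lemma \ref{ranks}, on these indices $\rho_i$ is non-increasing, with values between $1$ and $5r$. So $\rho_i$ is constant on some interval $i_1\le i\le i_1+\ell$, with
$$\ell\ge0.09\,q/r^2-1\ge0.08\,q/r^2 .$$

Let $\varepsilon$ be the least of the numbers $H_i\cdot\Gamma$, for $i_1\le i<i_1+\ell$. On $\Gamma$ we have $\deg\sG_j\le\rho_j\mu$ for every $j$, and
$$\deg\sG_{i_1+k}\le\rho_{i_1+k}\,\mu-k\varepsilon\qquad(0\le k\le\ell).$$
The sheaf $(\sO_Y\otimes V)/\sW_{i_1+\ell}$ is globally generated, of rank at most $q$. Therefore
$$0\le\sum_{j\le i_1+\ell}\deg\sG_j\le q\mu-\frac{\ell(\ell+1)}2\,\varepsilon .$$
It follows that $\varepsilon\le2q\mu/\ell^2\le400r^4\mu/q$.
\end{proof}

From now on the constants implied by the symbol $O$ are absolute.

\begin{lem}\label{mu}
Let $\Gamma$ be a test curve on which $T_Y$ is nef, and set $\sigma:=(D-K_Y)\cdot\Gamma$. Then $\mu_{\max}(\sG_j)\le O(r^7\sigma)$ for all $j$.
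\end{lem}

\begin{proof}
The slopes of $\Omega^1_Y$ on $\Gamma$ lie in $[K_Y\cdot\Gamma,0]$. Since $\sG_j\subset\sG_0\otimes\Sym^j\Omega^1_Y$, it is enough to treat $\sG_0$. By Lemma \ref{norms} (1), the norms of $\Omega^1_Y$, $\sL$ and $\sA$ are at most $\sigma$.

Let $\sM=M\cap\sA$. Then $\sA/\sM$ is the cokernel, modulo torsion, of $\sO_Y\otimes V\to\sA$. So $\|\sA/\sM\|\le4r\sigma$ by Lemma \ref{norms} (2).

For a vector bundle $E$, let $\Diff^k(E)$ be the sheaf of differential operators $\sO_Y\to E$ of order at most $k$, with $\sO_Y$ acting by precomposition. It has a filtration with quotients $E\otimes\Sym^jT_Y$, for $0\le j\le k$. Composition with $\Phi$ is an $\sO_Y$-linear map
$$\Diff^{2r}(\sL)\to\Diff^{2r+1}(\sA/\sM).$$
Both sides have norm $O(r\sigma)$, and the source has rank $O(r^3)$. Hence the kernel $\sP$ has norm $O(r^4\sigma)$.

The rule $Q\mapsto dQ(1)$ is a differential operator $\sP\to\sA$ of order at most $2r+1$. In the rational basis $P_1,\dots,P_h$ of $\sP$ it is the operator $dP$. It induces a linear map of jet bundles
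$$J^{7r+1}\sP\to J^{5r}\sA .$$
Both have norm $O(r^4\sigma)$, and the target has rank $O(r^3)$. So the cokernel modulo torsion, say $\mathcal Q$, has norm $O(r^7\sigma)$.

At a general point, a form $\omega\in V$ has a primitive with $(5r+1)$-jet in $I_{5r+1}$ if and only if the $5r$-jet of $\omega$ is that of some $dP\phi$. Hence $\sW_0$ is the kernel of the jet map $\sO_Y\otimes V\to\mathcal Q$, and $\sG_0\subset\mathcal Q$.
\end{proof}

Propositions \ref{tangency} and \ref{small}, together with Lemma \ref{mu}, give the result of this section. It requires nothing of the singularities of $D$.

\begin{thm}\label{web}
There is an absolute constant $C_0$ such that the following holds. Assume $q\ge100n^2$, and let $\Gamma$ be a test curve on which $T_Y$ is nef. Then there are an integer $1\le\rho\le5n$, a line bundle $H$, and a nonzero section $\Theta$ of $\Sym^\rho\Omega^1_Y\otimes H$ vanishing on the tangent vectors of $D$, with
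$$H\cdot\Gamma\le C_0\,n^{11}\,\frac{(D-K_Y)\cdot\Gamma}{q}.$$
\end{thm}

\begin{cor}\label{normal}
In the situation of Theorem \ref{web}, let $D_0$ be a component of $D$ which is numerically a positive multiple of $\Gamma$, and on which $T_Y$ is nef. Then its normal bundle satisfies $\deg N\le H\cdot D_0$.
\end{cor}

\begin{proof}
Suppose that $\Theta$ vanishes identically along $D_0$. Then there is a nonzero map $H^{-1}(D_0)\to\Sym^\rho\Omega^1_Y$. Restricting it to $\Gamma$ we get $D_0\cdot\Gamma\le H\cdot\Gamma$, so $D_0^2\le H\cdot D_0$. Now use (\ref{NleD}).

Otherwise $\Theta$ pulls back to a nonzero section on the normalisation of $D_0$. As it vanishes on the tangent lines, it defines a nonzero map $H^{-1}\to N^\vee\otimes\Sym^{\rho-1}\Omega^1_Y$. The slopes of the target are at most $-\deg N$.
\end{proof}

\section{The main theorem}

A transitive permutation group generated by transpositions is symmetric. Hence the generic covers in the Main Theorem have monodromy $\mathfrak S_n$: in (1) because $Y$ is simply connected, and in (3) because $F$ is a connected simply branched cover of $\mP^1$. So Sections 2 and 3 apply in all three cases.

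If $Y\to B$ is a ruled surface with fiber $\Lambda$, then $K_{Y/B}^2=0$ and $K_{Y/B}\cdot\Lambda=-2$. Consequently
\begin{equation}\label{ruled}
D^2=(D\cdot\Lambda)\,(-K_{Y/B}\cdot D).
\end{equation}

\subsection{Multiple planes with arbitrary branch curve}

We prove (2). The normal bundle of an irreducible plane curve has degree equal to the sum of the degree and the class of the curve, since $N^\vee(1)\subset\sO^{\oplus3}$ defines the dual curve. In particular $b+b^*\le b^2$ by (\ref{NleD}), so we may assume $q\ge100n^2$.

Take a general line as $\Gamma$, and add the inequalities of Corollary \ref{normal} over the components of $D$. We get
$$b+b^*\le H\cdot D\le C_0\,n^{11}\,\frac{b(b+3)}{q}\le 4C_0\,n^{11}\,\frac{b^2}{q}.$$
This proves (2). \qed

\subsection{Generic covers of rational surfaces}

We prove (1). Here $q=q(S)$, and we may assume $q\ge100n^2$.

By Riemann--Hurwitz, $D$ has even intersection with a general member of every base point free linear system. So $D$ is neither a fiber of a ruling nor a negative section. It is therefore nef and big, and $|D|$ is base point free. The bundle $T_Y$ is globally generated outside the negative section, if there is one. Hence it is nef on $D$ and on a general $\Gamma\in|D|$. In particular $\deg N\ge0$.

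We first show that
\begin{equation}\label{large}
D^2\ge4q^2,\qquad 0\le-K_Y\cdot D\le\frac{3D^2}{2q}.
\end{equation}
Let $\Lambda$ be a general member of a base point free linear system of smooth rational curves on $Y$. Then $\pi^{-1}(\Lambda)$ is connected, of genus at least $q$. If $\Lambda^2>0$, this follows from the vanishing of $H^1(S,\sO_S(-\pi^\star\Lambda))$. If $\Lambda^2=0$, then $\pi^{-1}(\Lambda)$ is a fiber of a morphism $S\to\mP^1$. It is connected, since otherwise the Stein factorisation would force $D$ to contain fibers of the ruling, and its genus is at least $q$ because the base is rational. Riemann--Hurwitz now gives $D\cdot\Lambda\ge2q$.

For $Y=\mP^2$ this proves (\ref{large}). If $Y$ is ruled, write $-K_{Y/\mP^1}=\Sigma_0+\Sigma_\infty$, where the two sections are disjoint and $\Sigma_\infty^2\ge0$. Applying the above to the fibers and to $|\Sigma_\infty|$, we see that both factors in (\ref{ruled}) are at least $2q$. Since $-K_Y$ is the sum of $-K_{Y/\mP^1}$ and two fibers, (\ref{large}) follows.

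Next we bound $\deg N$ from below. By the Bogomolov--Miyaoka--Yau inequality and the classification of surfaces \cite[Chapters VI and VII]{BHPV}, every smooth projective surface satisfies $K_S^2\le3c_2(S)$ or $K_S^2<0$. We have
$$K_S^2=nK_Y^2+2K_Y\cdot D+R^2,\qquad 3c_2(Y)-K_Y^2\le4 .$$
In the first case Lemma \ref{generic} (1) gives $R^2\le3\deg N+4n$. In the second case $R^2\le-2K_Y\cdot D$. In both cases Lemma \ref{generic} (2) yields
$$D^2\le n^2R^2\le3n^2\deg N+4n^3-2n^2K_Y\cdot D .$$
By (\ref{large}) the last two terms add up to at most $D^2/2$. Hence
$$D^2\le6n^2\deg N .$$

Finally we apply Theorem \ref{web} and Corollary \ref{normal} with $\Gamma\in|D|$. Since $(D-K_Y)\cdot D\le2D^2$, we obtain
$$D^2\le6n^2\,H\cdot D\le12\,C_0\,n^{13}\,\frac{D^2}{q}.$$
Thus $q\le12C_0n^{13}$. \qed

\subsection{The slope over an arbitrary base}

We prove (3). Now $q=q_f$, and again we may assume $q\ge100n^2$. Let $\delta=12\chi_f-K_f^2$ be the number of nodes in the fibers of $f$. Let $b=2g+2n-2$ be the degree of $D$ over $B$, so that $b\ge2q$.

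An irreducible curve of negative square on a complex ruled surface is a section. So $D$ is nef, and by (\ref{ruled}) we have $-K_{Y/B}\cdot D=D^2/b\ge0$.

Each node of a fiber of $f$ lies on $R$, and the image of $d\pi$ there is vertical. In the local forms of a generic cover, this image is the tangent line to the corresponding branch of $D$. Hence the nonzero map $T_{Y/B}|_R\to N$ vanishes at $\delta$ points at least, and
\begin{equation}\label{delta}
0\le\delta\le\deg N\le D^2 .
\end{equation}
If $D^2=0$, then $\delta=0$ and $s(f)=12$. Assume $D^2>0$. By Lemma \ref{generic} (2),
\begin{equation}\label{Kf}
K_f^2=R^2+2K_{Y/B}\cdot D\ge\Big(\frac1{n^2}-\frac2b\Big)D^2\ge\frac{D^2}{2n^2}.
\end{equation}

Let $t$ be a rational coordinate on $B$, and let $y$ be one along the ruling. Our assumption on the $g^1_n$ says that the restriction $M\to L\,dy$ is surjective. By Lemma \ref{basic} (2) we have $\dim M\le r$, so the restriction is an isomorphism. The system $\Phi u=0$ therefore reads
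$$\partial_tu=A\,\partial_yu,\qquad A\in\mathrm{End}_\mK(L).$$

The symbol of this system is generically invertible, so $P=0$. Thus, at a general point, $W_i$ consists of the forms whose $(5r+i)$-jet vanishes. The equation expresses every derivative of $u$ of positive order through the derivatives $\partial_y^ju$, with $j\geq 1$, of at most the same order. So $W_i$ is also defined by the vanishing of the $(5r+i)$-jet of the restriction of the form to the fiber. This has two consequences:
\begin{itemize}
\item $\theta_i(\partial_y)$ is injective for $i\ge1$;
\item every $\sG_i$ embeds in a bundle which has a filtration with quotients of the form $\sL(D+kK_{Y/B})$, where $k\ge1$.
\end{itemize}

Let $\Lambda$ be a fiber of the ruling. Choose a rational number $\epsilon>0$ with $\epsilon b\le D^2$, and let $\Gamma$ be a general curve in a very ample multiple of the ample class $D+\epsilon\Lambda$. Then $K_{Y/B}\cdot\Gamma<0$, so $\mu_{\max}(\sG_i)\le D\cdot\Gamma$ for all $i$, by Lemma \ref{norms} (1). Proposition \ref{small} provides an index $i$ with $\rho_i=\rho_{i+1}=\rho\geq 1$ and
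$$H_i\cdot(D+\epsilon\Lambda)\le\frac{800\,n^4D^2}{q}.$$

The restriction of $\Theta_i$ to vertical vectors is nonzero. It vanishes on an effective divisor $E$ in the class $H_i+\rho K_{Y/B}$, and
$$E\cdot D\le E\cdot(D+\epsilon\Lambda)\le\frac{800\,n^4D^2}{q}.$$
By Proposition \ref{tangency} and by continuity, $E$ passes through the centre of every branch of $D$ with vertical tangent line. If $D\not\subset E$, it follows that $\delta\le E\cdot D$. If $D\subset E$, then $D^2\le E\cdot D$ because $D$ is nef, and (\ref{delta}) gives the same inequality.

Together with (\ref{Kf}), this shows that $\delta\le1600\,n^6K_f^2/q_f$. Therefore
$$s(f)=\frac{12K_f^2}{K_f^2+\delta}\ge12-\frac{19200\,n^6}{q_f},$$
and the proof of the Main Theorem is complete. \qed

\begin{thebibliography}{BHPV}

\bibitem[AP]{AP} A. Alzati, G. P. Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. 59 (1992), 398--402.

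\bibitem[BGN]{BGN} M. \'A. Barja, V. Gonz\'alez-Alonso, J. C. Naranjo, \emph{Xiao's conjecture for general fibred surfaces}, J. Reine Angew. Math. 739 (2018), 297--308.

\bibitem[BaZ]{BaZ} M. \'A. Barja, F. Zucconi, \emph{On the slope of fibred surfaces}, Nagoya Math. J. 164 (2001), 103--131.

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer (2004).

\bibitem[BeZ]{BeZ} V. Beorchia, F. Zucconi, \emph{On the slope of fourgonal semistable fibrations}, Math. Res. Lett. 25 (2018), 723--757.

\bibitem[CL]{CL} J. I. Cogolludo-Agust\'in, A. Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. 697 (2014), 15--55.

\bibitem[dF]{dF} M. de Franchis, \emph{I piani doppi dotati di due o pi\`u differenziali totali di prima specie}, Rend. Accad. Lincei 13 (1904), 688--695.

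\bibitem[GH]{GH} P. Griffiths, J. Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 355--452.

\bibitem[Ku]{Ku} Vik. S. Kulikov, \emph{On Chisini's conjecture}, Izv. Math. 63 (1999), 1139--1170.

\bibitem[La]{La} R. Lazarsfeld, \emph{A Barth-type theorem for branched coverings of projective space}, Math. Ann. 249 (1980), 153--162.

\bibitem[LZ]{LZ} X. Lu, K. Zuo, \emph{On the slope conjecture of Barja and Stoppino for fibred surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 19 (2019), 1025--1064.

\bibitem[MR]{MR} J. C. McConnell, J. C. Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc. (2001).

\bibitem[N]{N} S. Yu. Nemirovski, \emph{Kulikov's theorem on the Chisini conjecture}, Izv. Math. 65 (2001), 71--74.

\bibitem[P]{P} G. P. Pirola, \emph{On a conjecture of Xiao}, J. Reine Angew. Math. 431 (1992), 75--89.

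\bibitem[X1]{X1} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987), 449--466.

\bibitem[X2]{X2} G. Xiao, \emph{Irregularity of surfaces with a linear pencil}, Duke Math. J. 55 (1987), 597--602.

\bibitem[Z]{Z} O. Zariski, \emph{On the irregularity of cyclic multiple planes}, Ann. of Math. 32 (1931), 485--511.

\end{thebibliography}
\end{document}
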